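\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}

\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\eq}{\operatorname{eq}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\fr}{Fra\"{\i}ss\'{e}}
\newcommand{\nes}{Ne\v{s}et\v{r}il}

\title{A Girth Ramsey Theorem for Arbitrary Substructures}
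\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for all finite ordered structures $A$ and $B$, in a signature that may contain partial functions, there is a system of copies of $B$ that is Ramsey for colorings of $A$ and is locally a tree. This extends the girth Ramsey theorem of Reiher and R\"odl from edges to arbitrary substructures. We deduce that, for every $g$, the ordered graphs of girth at least $g$ form a Ramsey class under embeddings closed for short paths, which answers a question of Hubi\v{c}ka and Kone\v{c}n\'y. We also deduce that finite lattices with linear extensions form a Ramsey class, and compute the Ramsey degree of every finite lattice. The proof transfers a partition theorem from a group.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the local structure of witnesses to the Ramsey property. Given finite ordered relational structures $A$ and $B$ and an integer $r$, the theorems of \nes--R\"odl \cite{NR77} and Abramson--Harrington \cite{AH} provide a structure $C$ such that every $r$-coloring of the copies of $A$ in $C$ is constant within some copy of $B$. The copies of $B$ in $C$ have to overlap a great deal. To keep $C$ inside a prescribed class one would like them nevertheless to overlap, at small scales, only in the pattern of a tree.

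The test case is the class of graphs of large girth. \nes\ and R\"odl \cite{NR87} proved that graphs of girth at least $g$ have the Ramsey property for colorings of edges when $g\le 8$. Reiher and R\"odl \cite{RR} proved this for all $g$, by a long sequence of nested partite constructions. Their \emph{girth Ramsey theorem} says more: every linear hypergraph has a Ramsey hypergraph, for colorings of edges, that is locally a forest of copies of it. For colorings of general structures the available substitute has been the iterated partite construction of Hubi\v{c}ka and \nes\ (\cite{HN}, \cite[Theorem 6.11]{HK}). There the small pieces of $C$ admit homomorphisms to trees of copies of $B$, but these need not be injective, so even $4$-cycles are not excluded. Accordingly, Hubi\v{c}ka and Kone\v{c}n\'y \cite[Question 8.3]{HK} ask for which $g\geq 5$ the graphs of girth at least $g$, expanded by functions that record short paths, have a precompact Ramsey expansion.

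The same obstacle appears in the Ramsey theory of lattices. \nes\ and R\"odl \cite{NR84} proved in 1984 that finite lattices have the Ramsey property for colorings of points. Posets \cite{NR84} and semilattices \cite{Sok} become Ramsey classes once linear extensions are added.\footnote{The abstract of \cite{Sok} has ``lattices'' in one place, but the class treated there is that of semilattices.} In contrast, no order expansion of the finite distributive lattices is Ramsey \cite{KS}, and Ma\v{s}ulovi\'c \cite{MasL} obtained similar negative results for the other nontrivial locally finite varieties of lattices. To our knowledge the class of all finite lattices has remained undecided.

Our main result, Theorem \ref{main}, provides locally tree-like Ramsey systems for all $A$ and $B$. It has the following consequences.
\begin{enumerate}
\item[(I)] For every $g$, the finite ordered graphs of girth at least $g$ have the Ramsey property with respect to subgraphs closed under paths of length less than $g/2$. The same holds for uniform hypergraphs (Theorem \ref{girth}). So the answer to the question of Hubi\v{c}ka and Kone\v{c}n\'y is ``for all $g$''.
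\item[(II)] The finite lattices with linear extensions have the Ramsey property with respect to sublattices (Theorem \ref{lattices}).
\end{enumerate}

One step of the proof resembles the work of Barto\v{s}ov\'a and Scow \cite{BS} on semi-retractions. They encode hypergraphs in a Boolean algebra, decode the whole algebra as a hypergraph, and pull colorings back along the decoding map. The hypergraph decoded from a Boolean algebra is full of short cycles. We build another host, a group, which is decoded by passing to cosets. Its elements are determined by their projections to boundedly many coordinates, and this suffices for a partition theorem. The bound is much larger for the group than for the relevant subgroups, and this prevents short cycles. The argument does not use the theorem of Reiher and R\"odl.

Section \ref{prelim} fixes notation and recalls earlier results. In Section \ref{applications} we state Theorem \ref{main} and derive (I) and (II). Section \ref{PHJ} contains the partition theorem for groups, and Section \ref{circuits} a criterion for a quotient of a chordal graph to acquire no new short cycles. In Section \ref{host} we construct the host and carry out the transfer, and in Section \ref{pictures} we finish the proof of Theorem \ref{main}. Section \ref{conclusion} discusses the origins of the methods. One algebraic lemma is proved in the Appendix.

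\section{Preliminaries}\label{prelim}

We write $\Nn=\{1,2,\ldots\}$, $[k]=\{1,\ldots,k\}$ and $(t,t']=\{t+1,\ldots,t'\}$. A signature $L$ consists of relation symbols and symbols for partial functions, all of positive arity. A \emph{substructure} is a possibly empty subset closed under the functions, with the induced structure. An \emph{ordered} structure is an $L$-structure together with a linear order, which is not counted among the relations of $L$. Isomorphisms of ordered structures preserve the order. The set of substructures of $C$ isomorphic to $A$ is denoted by $\binom CA$.

\subsection{Ramsey classes and their flows}

We write $C\to(B)^A_r$ if every $r$-coloring of $\binom CA$ is constant on $\binom{B'}A$ for some $B'\in\binom CB$.

\begin{dfn}
A class $\K$ of finite structures has the \emph{Ramsey property (RP)} if for all $A,B\in\K$ and $r\ge1$ some $C\in\K$ satisfies $C\to(B)^A_r$. The \emph{Ramsey degree} of $A$ in $\K$ is the least $d$ such that this holds for all $B$ and $r$ with ``is constant'' weakened to ``takes at most $d$ values''.
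\end{dfn}

A class of finite ordered structures with RP and joint embedding has amalgamation \cite{Nes}. Let $\K$ be a class of finite ordered structures, and let $\K_0$ be obtained by forgetting the orders. An order $<$ on $A\in\K_0$ is \emph{admissible} if $(A,<)\in\K$. The class $\K$ is \emph{reasonable} if, whenever $A\subseteq B$ are in $\K_0$, every admissible order on $A$ extends to one on $B$. It has the \emph{ordering property} if for every $(A,<)\in\K$ there is $B\in\K_0$ all of whose admissible orderings contain a copy of $(A,<)$.

\begin{thm}[{\cite[Theorem 7.5 and Section 10]{KPT}}]\label{kpt}
Let $\K$ be a reasonable \fr\ class of finite ordered structures with RP and the ordering property. Then $\K_0$ is a \fr\ class, and the Ramsey degree of $A\in\K_0$ is the number of admissible orders on $A$ divided by $|\Aut(A)|$. The universal minimal flow of the automorphism group of the \fr\ limit of $\K_0$ is the space of linear orders on the limit that are admissible on every finite substructure.
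\end{thm}

\subsection{Semi-retractions}\label{semi}

\begin{dfn}[\cite{Scow}]
A \emph{semi-retraction} between structures $\mathcal A$ and $\mathcal M$, possibly in different signatures, is a pair of injections $\mathcal A\xrightarrow{e}\mathcal M\xrightarrow{f}\mathcal A$, each preserving equality of quantifier-free types of tuples, such that $fe$ is an embedding.
\end{dfn}

The transfer argument of \cite[Section 5]{BS} runs as follows. A coloring in $\mathcal A$ is pulled back along $f$. A partition theorem in $\mathcal M$ gives a homogeneous copy of the code $e(B)$, and $f$ turns any copy of the code into a copy of $B$. Our transfer in Section \ref{host} has a similar form. As with the pre-adjunctions of \cite{MasP}, we encode only one finite object at a time. The object will be the edge set $X$ of a partite hypergraph, the host will be a group, and the copies of the code will be certain configurations $(gx^\gamma)_{x\in X}$. The decoding map will send a group element to a tuple of cosets.

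\subsection{Acyclic families}

In a graph, we write $u\simeq v$, and say that $u$ is \emph{near} $v$, if $u$ and $v$ are equal or adjacent. Cliques are finite sets of pairwise near vertices. A \emph{hole} is an induced cycle of length at least $4$, and a graph without holes is \emph{chordal}. We use the following standard facts; for the first two see \cite{Gav}.
\begin{enumerate}
\item[(C1)] The intersection graph of a family of subtrees of a tree is chordal. Finitely many pairwise intersecting subtrees have a common node.
\item[(C2)] The maximal cliques of a finite chordal graph are the nodes of a tree in which the cliques containing any given vertex form a subtree. The intersection of two adjacent nodes separates the graph.
\item[(C3)] If $\ell\ge2$ and $p_t\simeq p_{t+1}$ for all $t\in\Z/\ell\Z$ in a chordal graph, then $p_{t-1}\simeq p_{t+1}$ for some $t$.
\end{enumerate}
For (C3), note that when $\ell\geq4$ two non-consecutive terms are near. Splitting repeatedly along such pairs triangulates the $\ell$-gon, and a triangulated polygon has an ear.

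The next definition is a local form of hypergraph acyclicity \cite{BFMY}, close to that of \cite{Otto}.

\begin{dfn}
Let $\B$ be a family of sets. The graph $\Gamma(\B)$ on $\bigcup\B$ joins two distinct elements if they lie in a common member. We say that $\B$ is \emph{$n$-acyclic} if every clique of $\Gamma(\B)$ lies in a member of $\B$ and $\Gamma(\B)$ has no hole of length at most $n$.
\end{dfn}

\begin{obs}\label{tree}
Let $\B$ be $n$-acyclic and let $Z\subseteq\bigcup\B$ with $1\le|Z|\le n$. By (C2), there is a finite tree, whose nodes are members of $\B$, such that each set $B'\cap Z$ with $B'\in\B$ lies in a node, and the nodes containing any given $z\in Z$ form a subtree. We call it a \emph{tree for $Z$}. If all members of $\B$ have the same finite size, then every member contained in $Z$ is a node.
\end{obs}

\section{Acyclic Systems, Girth and Lattices}\label{applications}

In this section we state the main theorem and draw its consequences. Its proof is completed in Section \ref{pictures}.

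\begin{thm}\label{main}
Let $A$ and $B$ be nonempty finite ordered $L$-structures with $\binom BA\neq\emptyset$, and let $r\ge1$. There is an integer $m$ such that for every $n$ there are a countable ordered $L$-structure $C$, a family $\B\subseteq\binom CB$ covering $C$, and a finite subfamily $\B_0\subseteq\B$ with the following properties.
\begin{enumerate}
\item Every $r$-coloring of $\binom CA$ is constant on $\binom{B'}A$ for some $B'\in\B_0$.
\item The family $\B$ is $n$-acyclic. Every tuple in a relation of $C$, or in the domain of a function of $C$, lies in a member of $\B$.
\item If $B',B''\in\B$ are distinct, then $B'\cap B''$ is contained in a member of $\binom{B'}A$.
\item Some map $\pi:C\to[m]$ is strictly increasing on every member of $\B$.
\end{enumerate}
If $L$ is relational, then $C$ can be taken finite.
\end{thm}

Note that $B'\cap B''$ is a substructure of both $B'$ and $B''$. Thus the function symbols let us prescribe along which sets the copies may meet. Taking $A$ and $B$ to be complete graphs gives a first consequence.

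\begin{cor}
For all $1\le a\le b$ and all $r,n$ there is a finite graph $H\to(K_b)^{K_a}_r$ that has no clique of size $b+1$ and no hole of length at most $n$.
\end{cor}

\subsection{Graphs and hypergraphs of large girth}

Fix $u\geq2$ and $g\ge3$. A \emph{path} of length $\ell\geq1$ in a $u$-uniform hypergraph is a sequence $v_0,e_1,v_1,\ldots,e_\ell,v_\ell$ of distinct vertices and distinct edges with $v_{t-1},v_t\in e_t$. A \emph{cycle} is defined likewise, with $\ell\ge2$ and $v_\ell=v_0$. The \emph{girth} is the least length of a cycle. Call a path \emph{short} if its length is less than $g/2$. If the girth is at least $g$, then two vertices are joined by at most one short path. A set of vertices, or the hypergraph induced on it, is \emph{convex} if it contains all edges of every short path whose ends it contains.

\begin{thm}\label{girth}
Let $A$ and $B$ be finite ordered $u$-uniform hypergraphs of girth at least $g$, and let $r\geq1$. There is a finite ordered $u$-uniform hypergraph $H$ of girth at least $g$ such that, for every $r$-coloring of the convex copies of $A$ in $H$, some convex copy of $B$ has all its convex copies of $A$ of one color.
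\end{thm}

\begin{proof}
Expand $A$ and $B$ by partial binary functions $f_t$, where $f_t(v,w)$ is the $t$-th smallest vertex in the union of the edges of the short path from $v$ to $w$. The substructures of $B$ are now its convex subsets, and $\binom BA$ consists of the convex copies of $A$. We may assume that $A$ and $\binom BA$ are nonempty. Apply Theorem \ref{main} with $n=|B|+gu$. Then $C$ is a hypergraph, each of its edges lies in a member of $\B$, and the intersection of two members is convex in both.

Let $W$ be either a cycle of length less than $g$ in $C$, or a short path with both ends in some $B'\in\B$. Let $Z$ be the union of the edges of $W$, together with $B'$ in the second case. In a tree for $Z$, take a minimal subtree such that every edge of $W$ lies in one of its nodes and, in the second case, $B'$ is one of its nodes.

Suppose that this subtree has more than one node. Let $D$ be a leaf, different from $B'$ in the second case, and let $D'$ be its neighbor. Call an edge of $W$ \emph{private to $D$} if it lies in no other node of the subtree. Such edges exist by minimality. If $W$ is a cycle, not all its edges are private to $D$, because there is a second leaf. So a maximal run of consecutive edges private to $D$ is a path in $D$. Each of its ends lies in another node as well, and hence in $D\cap D'$. Since $D\cap D'$ is convex in $D$ and does not contain the edges of the run, the run has length at least $g/2$. This is impossible if $W$ is a short path. If $W$ is a cycle, two leaves give two runs with no common edge, so $W$ has length at least $g$, again a contradiction.

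Thus the subtree has a single node. It follows that $C$ has girth at least $g$ and that every member of $\B$ is convex in $C$. Let $H$ be the hypergraph induced on $\bigcup\B_0$. A convex subset of a member of $\B_0$ is convex in $H$, so property (1) gives the conclusion.
\end{proof}

For $u=2$, the theorem says that the graphs of girth at least $g$, with functions recording their short paths, become a Ramsey class when arbitrary linear orders are added. This expansion is precompact, since a finite structure has finitely many orderings. When $A$ is an edge, Theorem \ref{girth} gives the girth-preserving Ramsey theorem of \cite{RR}. The case $g=3$ is the Ramsey theorem for linear hypergraphs from \cite{BNRR}.

\begin{rmk}
Convexity cannot simply be dropped. For graphs and $g\geq6$, color each non-adjacent pair according to whether it has a common neighbor. Every induced path on four vertices then receives both colors.
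\end{rmk}

\subsection{Finite lattices}

We regard lattices as nonempty structures in the signature $\{\wedge,\vee\}$. We will use the fact that a linear extension of an induced subposet of a finite poset extends to a linear extension of the whole poset.

\begin{thm}\label{lattices}
The class of finite lattices ordered by linear extensions has RP.
\end{thm}

\begin{proof}
Fix $A$, $B$ and $r$, where we may assume $\binom BA\ne\emptyset$. Take $m$ from Theorem \ref{main}, and then $C,\B,\B_0$ for $n=|B|+2m$. Two members of $\B$ are disjoint or meet in a common sublattice, so their lattice orders and operations agree where both are defined. Let $\sqsubseteq$ be the transitive closure of the union of these lattice orders. It is contained in the linear order of $C$, so it is a partial order. By (4), each instance of $\sqsubseteq$ is witnessed by a chain of at most $m$ elements, every step of which holds in a member of $\B$.

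Let $B'\in\B$, $a,a'\in B'$ and $a,a'\sqsubseteq c$. Let $Z$ consist of $B'$ and two witnessing chains. In a tree for $Z$, let $B'=D_0,\ldots,D_\ell$ be the path from $B'$ to the closest node containing $c$. We claim that there are elements
\begin{equation}\label{chain}
a=z_0,z_1,\ldots,z_{\ell+1}=c\quad\text{with } z_i,z_{i+1}\in D_i\text{ and } z_i\le z_{i+1}\text{ in }D_i .
\end{equation}
Each step of the chain from $a$ to $c$ holds in some node, and two nodes containing the same element of the chain are joined through nodes containing it. Hence \eqref{chain} holds for some walk in the tree with the same ends as our path. If $D_{i-1}=D_{i+1}$ in such a walk, then $z_i,z_{i+1}\in D_{i-1}\cap D_i$, so $z_{i-1}\le z_{i+2}$ in $D_{i-1}$, and the walk can be shortened. Repeating this proves the claim.

If $c\in B'$, then $\ell=0$ and $a\le c$ in $B'$. So $\sqsubseteq$ induces the lattice order on $B'$. In general, take elements $z'_i$ as in \eqref{chain} for $a'$. Then $z_i\vee z_i'\le z_{i+1}\vee z'_{i+1}$ in $D_i$ for every $i$, whence $a\vee a'\sqsubseteq c$. Thus joins in $B'$ are least upper bounds in $(C,\sqsubseteq)$. Dually, meets in $B'$ are greatest lower bounds.

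Let $D$ be the Dedekind--MacNeille completion of the finite poset $(\bigcup\B_0,\sqsubseteq)$. The completion preserves existing suprema and infima, so all members of $\B_0$ are sublattices of $D$. Extend the linear order of $\bigcup\B_0$ to a linear extension of $D$. By (1), $D\to(B)^A_r$.
\end{proof}

\begin{cor}
The Ramsey degree of a finite lattice $A$ in the class of finite lattices is $e(A)/|\Aut(A)|$, where $e(A)$ is the number of linear extensions of $A$. If $\mathbb L$ is the \fr\ limit of the finite lattices, then the universal minimal flow of $\Aut(\mathbb L)$ is the space of linear extensions of $\mathbb L$.
\end{cor}

\begin{proof}
The class in Theorem \ref{lattices} is hereditary and reasonable, and ordinal sums give joint embedding. Having RP, it is a \fr\ class. By Theorem \ref{kpt} it remains to check the ordering property, which we do by the usual comparison of two orders.

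Given $(A,\prec)$, let $(B,\prec)$ be the ordinal sum of $(A,\prec)$ and the pentagon $\{0,x,y,z,1\}$, where $x<z$, the element $y$ is incomparable with both, and $x\prec y\prec z$. Let $E$ be the four-element Boolean lattice with a linear extension, and take $(D,\prec)\to(B,\prec)^E_2$. Given any linear extension $\prec'$ of $D$, color each copy of $E$ according to whether $\prec$ and $\prec'$ agree on it. Every incomparable pair generates a copy of $E$. So in a homogeneous copy of $(B,\prec)$ the two orders agree on all incomparable pairs or on none. The second alternative gives $z\prec'y\prec'x$, contradicting $x<z$. Hence $(D,\prec')$ contains $(A,\prec)$.
\end{proof}

\section{A polynomial Hales--Jewett theorem for arbitrary groups}\label{PHJ}

Fix $s\ge1$ and a group $G_S$ for each $S\subseteq\Nn$ with $|S|\le s$. Let $G=\prod_SG_S$, and let $G(t,t']$ be the subgroup of those $g$ with $g_S=1$ whenever $S\cap(t,t']=\emptyset$.

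\begin{dfn}
Let $t\geq0$. A map $P$ from the finite subsets of $\{t+1,t+2,\ldots\}$ to $G$ is \emph{$t$-local} if $P(\emptyset)=1$ and $P(\gamma)_S=P(\gamma\cap S)_S$ for all $\gamma$ and $S$.
\end{dfn}

The following is a variant of the polynomial Hales--Jewett theorem \cite{BL99} in which nothing is assumed about the groups. We prove it by PET induction \cite{Ber} and color focusing, as in \cite{Wal}.

\begin{thm}\label{phj}
Let $\PP$ be a finite set of $t$-local maps and let $r\ge1$. There are $t'>t$ and a finite $W\subseteq G(t,t']$ such that, for every $r$-coloring of $W$, some set
\[
\{g\}\cup\{gP(\gamma):P\in\PP\},\qquad \emptyset\neq\gamma\subseteq(t,t'],
\]
is a monochromatic subset of $W$.
\end{thm}

\begin{proof}
Call such sets \emph{configurations}. The \emph{degree} of a $t$-local map $P$ is the largest $d$ such that $P(\cdot)_S$ is not identically $1$ for some $S$ with exactly $d$ elements above $t$. The trivial map has degree $0$. The \emph{leading term} of a map $P$ of degree $d\ge1$ is the family of functions $P(\cdot)_S$, over all $S$ with exactly $d$ elements above $t$. The \emph{weight} of $\PP$ is $(w_s,\ldots,w_1)$, where $w_d$ is the number of distinct leading terms of members of degree $d$. We use induction on the weight in the lexicographic order, for all $t$ and $r$ at once. The trivial map may be discarded. If $\PP$ is empty, take $t'=t+1$ and $W=\{1\}$. Otherwise fix $P_1\in\PP$ of least degree.

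We construct $t_\ell\geq t$ and finite $W_\ell\subseteq G(t,t_\ell]$ such that every $r$-coloring of $W_\ell$ has either a monochromatic configuration with $\gamma\subseteq(t,t_\ell]$, or an \emph{$\ell$-fan}. The latter consists of $g\in W_\ell$ and nonempty $\beta_1,\ldots,\beta_\ell\subseteq(t,t_\ell]$ such that the sets $\{gP(\beta_i):P\in\PP\}$ are monochromatic subsets of $W_\ell$ of distinct colors. If there is no monochromatic configuration, then $g$ has yet another color. So $W_r$ will prove the theorem.

Start with $t_0=t$ and $W_0=\{1\}$. Given $t_\ell$ and $W_\ell$, let $\RR$ be the finite set of $t_\ell$-local maps
\[
R_{g,\beta,P}(\gamma)=g\,P_1(\gamma)^{-1}P(\beta\cup\gamma)P(\beta)^{-1}g^{-1}
\qquad(g\in W_\ell,\ \beta\subseteq(t,t_\ell],\ P\in\PP).
\]
If $P$ has degree $d$ and $S$ has at least $d$ elements above $t_\ell$, then
\begin{equation}\label{lead}
R_{g,\beta,P}(\gamma)_S=P_1(\gamma)_S^{-1}P(\gamma)_S .
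\end{equation}
Indeed, if $S$ misses $(t,t_\ell]$, then $g_S=P(\beta)_S=1$ and $P(\beta\cup\gamma)_S=P(\gamma)_S$. Otherwise $S$ has more than $d$ elements above $t$, so $P$ and $P_1$ are trivial at $S$ and both sides equal $1$.

By \eqref{lead}, the members of $\RR$ that arise from a given leading term of degree $d$ either all have degree $d$ and a common leading term, or all have degree less than $d$. The second case occurs for the leading term of $P_1$. Let $d^*$ be the largest degree at which it occurs. In passing from $\PP$ to $\RR$, the entries $w_d$ with $d>d^*$ do not increase, and $w_{d^*}$ decreases. So the induction hypothesis applies to $\RR$ with $r^{|W_\ell|}$ colors. It gives $t_{\ell+1}$ and $W'\subseteq G(t_\ell,t_{\ell+1}]$. Put
\[
W_{\ell+1}=\{hgP_1(\gamma)^{-1}:h\in W',\ g\in W_\ell,\ \gamma\subseteq(t_\ell,t_{\ell+1}]\}\supseteq W'W_\ell .
\]

Let $\chi$ be an $r$-coloring of $W_{\ell+1}$ with no monochromatic configuration. Color $h\in W'$ by the function $w\mapsto\chi(hw)$ on $W_\ell$. We obtain $h\in W'$ and a nonempty $\gamma\subseteq(t_\ell,t_{\ell+1}]$ such that $hR(\gamma)\in W'$ and $\chi(hR(\gamma)w)=\chi(hw)$ for all $R\in\RR$ and $w\in W_\ell$. The coloring $w\mapsto\chi(hw)$ has an $\ell$-fan $g,\beta_1,\ldots,\beta_\ell$. Set $\beta_0=\emptyset$ and $g'=hgP_1(\gamma)^{-1}$. For $0\le i\le\ell$ and $P\in\PP$, the element
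\[
g'P(\beta_i\cup\gamma)=hR_{g,\beta_i,P}(\gamma)\cdot gP(\beta_i)
\]
has the color of $hgP(\beta_i)$. Hence $g'$ and the sets $\beta_i\cup\gamma$ form an $(\ell+1)$-fan.
\end{proof}

\begin{cor}\label{subgroup}
Let $\PP$ be a finite set of $0$-local maps with values in a subgroup $H\le G$, and let $r\geq1$. There is a finite set of pairs $(h,\gamma)$, with $h\in H$ and $\gamma\ne\emptyset$, such that every $r$-coloring of $H$ is constant on $\{hP(\gamma):P\in\PP\}$ for one of these pairs.
\end{cor}

\begin{proof}
A choice of representatives of the left cosets of $H$ gives $\theta:G\to H$ with $\theta(gh)=\theta(g)h$ for all $h\in H$. Compose the coloring with $\theta$, and use the pairs $(\theta(g),\gamma)$ with $g\in W$ and $\emptyset\neq\gamma\subseteq(0,t']$.
\end{proof}

\section{Circuits and diagrams}\label{circuits}

In this section a group $G$ acts on a connected chordal graph $\Gamma$. For each vertex $v$ we are given a subgroup $R_v$ of the stabilizer of $v$, and $R_{gv}=gR_vg^{-1}$ for all $g\in G$.

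\begin{dfn}
A \emph{circuit} of length $\ell\ge1$ is a sequence $(v_0,\lambda_1,v_1,\ldots,\lambda_\ell,v_\ell)$ of vertices $v_t$ and \emph{labels} $\lambda_t\in G$, with $v_\ell=v_0$ and $v_{t-1}\simeq\lambda_tv_t$. Indices are read modulo $\ell$. Its \emph{holonomy} is $\lambda_1\cdots\lambda_\ell$. It is \emph{flat} if
\[
1\in\lambda_1R_{v_1}\lambda_2R_{v_2}\cdots\lambda_\ell R_{v_\ell}.
\]
For $\ell\ge2$, a \emph{shortcut at $t$} is an element $\nu\in R_{v_t}$ with $v_{t-1}\simeq\lambda_t\nu\lambda_{t+1}v_{t+1}$. The \emph{shortened circuit} is obtained by replacing $\lambda_t,v_t,\lambda_{t+1}$ with the single label $\lambda_t\nu\lambda_{t+1}$.
\end{dfn}

Flatness does not depend on the starting point or the direction of a circuit.

\begin{obs}\label{short}
If a shortened circuit is flat, then so is the original. Conversely, a flat circuit of length at least $2$ has a shortcut for which the shortened circuit is flat. To see this, let $\lambda_1\nu_1\cdots\lambda_\ell\nu_\ell=1$ with $\nu_t\in R_{v_t}$, and apply (C3) to $p_t=\lambda_1\nu_1\cdots\lambda_t\nu_tv_t$. If $p_{t-1}\simeq p_{t+1}$, then $\nu_t$ is the required shortcut.
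\end{obs}

The next proposition is an elementary relative of the developability theorem for locally large complexes of groups \cite{JS}.

\begin{prop}\label{filling}
Let $n\ge3$. Suppose that, for every vertex $v$, each circuit of length at most $2n$ with all vertices adjacent to $v$ and all labels in $R_v$ is flat. Then each circuit of length at most $n$ whose holonomy lies in $\langle R_v:v\in\Gamma\rangle$ is flat.
\end{prop}

\begin{proof}
A \emph{diagram} is a finite connected plane multigraph whose outer face is bounded by a cycle, possibly of length $1$ or $2$, with the following data. Each vertex $u$ has a value $f(u)\in\Gamma$. Each oriented edge from $u$ to $u'$ has a label $\lambda\in G$ with $f(u)\simeq\lambda f(u')$, and the reverse edge has label $\lambda^{-1}$. We require the boundary walk of every bounded face to read a flat circuit.

Every circuit as in the conclusion is the outer boundary of a diagram. Indeed, write $\lambda_1\cdots\lambda_\ell\nu_1\cdots\nu_q=1$ with $\nu_j\in R_{w_j}$. Draw the circuit as a cycle. Inside it, attach at $v_0$ pendant paths with all labels $1$, the $j$-th of which follows a walk in $\Gamma$ from $v_0$ to $w_j$. The only bounded face is flat, as we see by using $\nu_j$ at the tip of the $j$-th path.

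Two operations turn diagrams into diagrams. First, we may delete an edge that separates two distinct bounded faces. If its label is $\lambda$, then flatness of the two faces expresses $\lambda^{-1}$ and $\lambda$ as products along their remaining sides, and multiplying these expressions shows that the merged face is flat. Second, by Observation \ref{short}, we may cut a flat triangle off a bounded face of length at least $4$, using a new edge labeled $\lambda_t\nu_t\lambda_{t+1}$.

Suppose that some diagram has a non-flat outer boundary of length $\ell\le n$, and choose one with the fewest vertices. Let $p$ be the number of its interior vertices. Delete edges until just one bounded face is left. If $p=0$, this face is bounded by the outer cycle, a contradiction. So $p\geq1$, the face has length $\ell+2p\geq3$, and we may cut it into faces of length $3$. By Euler's formula there are now
\begin{equation}\label{euler}
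3p+2\ell-3
\end{equation}
edges. Boundary vertices have degree at least $2$, so the interior degrees sum to at most $6p+2\ell-6\le2np$. Choose an interior vertex $u$ of degree $d\le2n$.

Suppose there is a loop at $u$. The part on and inside the loop is a diagram with fewer vertices, so the loop is flat. This part has an interior vertex, since \eqref{euler} is negative for $p=0$ and $\ell=1$. Erasing the inside of the loop gives a smaller counterexample. So there is no loop at $u$, and the $d$ corners at $u$ belong to $d$ distinct triangles.

Let $v=f(u)$. Let the edges leaving $u$, in cyclic order, have labels $\mu_t$ and end at vertices with values $w_t$. Let $c=(w_0,\lambda_1,w_1,\ldots,\lambda_d,w_d)$ be the circuit read on the sides opposite to $u$. Flatness of the triangles gives $a_t\in R_{w_{t-1}}$ and $b_t\in R_{w_t}$ such that
\[
\lambda'_t:=\mu_{t-1}a_t\lambda_tb_t\mu_t^{-1}\in R_v .
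\]
The vertices $w'_t=\mu_tw_t$ are near $v$, and with the labels $\lambda'_t$ they form a circuit $c'$. If some $w_t'$ equals $v$, then $c'$ is flat because its labels lie in $R_{w'_t}$. Otherwise $c'$ is flat by hypothesis. Now
\[
\lambda'_1R_{w'_1}\cdots\lambda'_dR_{w'_d}=\mu_0a_1\bigl(\lambda_1R_{w_1}\cdots\lambda_dR_{w_d}\bigr)\mu_0^{-1},
\]
and $a_1\in R_{w_d}$, so $c$ is flat too. Deleting $u$ merges the $d$ triangles into one face with boundary $c$. This gives a smaller counterexample, a contradiction.
\end{proof}

\section{Transferring the RP from a group}\label{host}

Fix a finite $k$-partite $k$-uniform hypergraph with vertex set $Q$, nonempty edge set $X$, and no isolated vertices. We write edges as tuples $x=(x_1,\ldots,x_k)$, with $x_i$ in the $i$-th part, and put $\eq(x,y)=\{i:x_i=y_i\}$. The goal of this section is the following partite lemma.

\begin{thm}\label{partite}
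For all $r\geq1$ and $n\ge3$ there are a countable set $K$, a countable family of injections $\iota_b:Q\to K$ $(b\in\Lambda)$, and a finite $\Lambda_0\subseteq\Lambda$ such that:
\begin{enumerate}
\item[(a)] The sets $\iota_b(Q)$ form an $n$-acyclic family covering $K$.
\item[(b)] For $b\ne b'$ there are $x,x'\in X$ and a set $I\subseteq[k]$, which is an intersection of sets of the form $\eq(y,z)$, such that $\iota_b(q)=\iota_{b'}(q')$ if and only if $(q,q')=(x_i,x'_i)$ for some $i\in I$.
\item[(c)] Every $r$-coloring of $K^k$ is constant on $\{\iota_b(x):x\in X\}$ for some $b\in\Lambda_0$.
\end{enumerate}
\end{thm}

We first build a tree of copies of $Q$, and then divide it by a normal subgroup.

\subsection{The tree of copies}

Fix $o\in X$. Let $F$ be the free group on symbols $x^\gamma$, where $x\in X\setminus\{o\}$ and $\gamma\subseteq\Nn$ is finite and nonempty. Put $o^\gamma=1$ and $x^\emptyset=1$. Call the elements of $F$ \emph{chambers}, and the pairs $(g,\gamma)$ with $g\in F$ and $\gamma\neq\emptyset$ \emph{blocks}. For each $x\in X$, join the block $(g,\gamma)$ to the chamber $gx^\gamma$ by an edge labeled $x$. The resulting graph $\T$ is a tree, since contracting the edges labeled $o$ gives the Cayley graph of $F$. For $I\subseteq[k]$ let
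\[
F_I=\bigl\langle (x^\gamma)^{-1}y^\gamma:\ x,y\in X,\ I\subseteq\eq(x,y),\ \gamma\neq\emptyset\bigr\rangle .
\]
Thus $F_\emptyset=F$ and $F_{[k]}=1$. For chambers $g$ and $h$,
\begin{equation}\label{path}
\parbox{0.83\textwidth}{$g^{-1}h\in F_I$ if and only if $I\subseteq\eq(x,y)$ whenever the path from $g$ to $h$ in $\T$ passes through a block along edges labeled $x$ and $y$.}
\end{equation}
Indeed, $g^{-1}h\in F_I$ says that some walk from $g$ to $h$ has this property, and the property survives the removal of backtracks. In particular $F_I\cap F_J=F_{I\cup J}$.

A \emph{point} is a pair $[g,i]=(gF_{\{i\}},i)$ with $g\in F$ and $i\in[k]$. We say that the chamber $g$ \emph{contains} the points $[g,1],\ldots,[g,k]$, and that a block contains the points of the chambers adjacent to it. By \eqref{path}, the nodes containing a given point form a subtree of $\T$, and for $b=(g,\gamma)$ the rule
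\[
\iota_b(x_i)=[gx^\gamma,i]
\]
defines a bijection from $Q$ onto the points of $b$. These maps satisfy (b): take for $x$ and $x'$ the first and last labels on the path from $b$ to $b'$, and apply \eqref{path} to the first and last chambers on this path.

Let $T$ be the graph joining distinct points that lie in a common block. By (C1), $T$ is chordal and every clique lies in a block. A clique is a \emph{face} if it lies in a chamber. A face contained in a block $b$ lies in a chamber adjacent to $b$. So a clique in $b$ is a face exactly when its preimage under $\iota_b$ lies in an edge. A clique that is not a face lies in only one block. For a clique $\sigma$, let $\St(\sigma)$ be the set of points near all points of $\sigma$, and let $\Lk(\sigma)$ be the graph induced on $\St(\sigma)\setminus\sigma$. We abbreviate $\sigma\cup\{v\}$ to $\sigma\cup v$.

The group $F$ acts on the left on $\T$ and $T$, freely on blocks, and $\iota_{hb}=h\iota_b$. Let $F_\sigma$ be the pointwise stabilizer of a clique $\sigma$. The faces are the translates of the sets $\sigma_I=\{[1,i]:i\in I\}$, and $F_{\sigma_I}=F_I$. If $\sigma$ is not a face, then $F_\sigma=1$.

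\subsection{Projections and the host}

For a finite $S\subseteq\Nn$, let $\rho_S$ be the endomorphism of $F$ given by $x^\gamma\mapsto x^{\gamma\cap S}$. Then $\rho_S\rho_{S'}=\rho_{S\cap S'}$. Call a subgroup \emph{invariant} if every $\rho_S$ maps it into itself. Each $F_I$ is invariant, so we may define $\rho_S[g,i]=[\rho_Sg,i]$. We have $\rho_S(hv)=\rho_S(h)\rho_S(v)$ for points $v$, and $\rho_S$ fixes the points of $\sigma_I$.

Let $b=(g,\gamma)$ be a block. If $\gamma\cap S=\emptyset$, then $\rho_S$ maps all points of $b$ into one chamber. If $\gamma\cap S\ne\emptyset$, we put $\rho_Sb=(\rho_Sg,\gamma\cap S)$, and then $\rho_S\iota_b=\iota_{\rho_Sb}$. Hence $\rho_S$ preserves nearness and sends faces to faces, and
\begin{equation}\label{inj}
\parbox{0.83\textwidth}{if $\gamma\cap S\neq\emptyset$, then $\rho_S$ is injective on the points of $(g,\gamma)$ and sends non-faces in this block to non-faces.}
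\end{equation}
Any finitely many points and group elements are fixed by $\rho_\Omega$ for all large enough finite $\Omega$.

Put $n_j=2^jn$, $s_k=1$, and $s_j=n_j(2s_{j+1}+2)$ for $0\le j<k$. By downward recursion on $I\subseteq[k]$, define
\begin{align*}
M_I&=\text{the normal closure in $F_I$ of }\textstyle\bigcup_{i\notin I}N_{I\cup\{i\}},\\
N_I&=\{g\in F_I:\rho_Sg\in M_I\text{ whenever }|S|\le s_{|I|}\}.
\end{align*}
By induction these are invariant normal subgroups of $F_I$, and $M_I\le N_I$. Since $\rho_S$ is idempotent,
\begin{equation}\label{local}
\text{if $g\in F_I$ and $\rho_Sg\in N_I$ whenever $|S|\le s_{|I|}$, then $g\in N_I$.}
\end{equation}
Our host will be the group $F/N_\emptyset$.

For a face $\sigma=g\sigma_I$ let $N_\sigma=gN_Ig^{-1}$, and for other cliques let $N_\sigma=1$. Then $N_\sigma\trianglelefteq F_\sigma$, $N_{g\sigma}=gN_\sigma g^{-1}$, $\rho_SN_\sigma\le N_{\rho_S\sigma}$, and $N_\tau\le N_\sigma$ when $\sigma\subseteq\tau$. A \emph{circuit over $\sigma$} is a circuit for the action of $F_\sigma$ on $\Lk(\sigma)$, with $R_v=N_{\sigma\cup v}$. We say that $\sigma$ is \emph{good} if every circuit over $\sigma$ of length at most $n_{|\sigma|}$ with holonomy in $N_\sigma$ is flat.

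\begin{prop}\label{good}
Every clique of $T$, including the empty one, is good.
\end{prop}

The proof is a downward induction. To prepare it, we first draw some consequences of goodness for a single clique.

\begin{lem}\label{lift}
Let $\sigma$ be good, $v,w,w'\in\St(\sigma)$, and $\nu\in N_\sigma$.
\begin{enumerate}
\item If $v\simeq\nu v$, then $\nu v=v$.
\item If $v\simeq w$ and $v\simeq\nu w$, then $\nu w=\nu'w$ for some $\nu'\in N_{\sigma\cup v}$.
\item If $v\simeq w$, $v\simeq w'$ and $w\simeq\nu w'$, then $w\simeq\nu'w'$ for some $\nu'\in N_{\sigma\cup v}$.
\end{enumerate}
\end{lem}

\begin{proof}
Each statement is immediate if one of the points it mentions lies in $\sigma$. Otherwise consider the circuits $(v,\nu,v)$, $(v,\nu,w,1,v)$ and $(w,\nu,w',1,v,1,w)$. Flatness gives $\nu\in R_v$, $\nu\in R_vR_w$ and $\nu\in R_wR_vR_{w'}$, respectively. In the last two cases take for $\nu'$ the factor in $R_v$.
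\end{proof}

\subsection{Bounded witnesses}

In this subsection fix $J\subseteq[k]$, and write $\sigma=\sigma_J$, $N=N_J$ and $s=s_{|J|}$. Two points, blocks or group elements are \emph{equivalent}, written $\equiv$, if they lie in the same orbit of $N$. Projections preserve equivalence. The next lemma is proved in the Appendix.

\begin{lem}\label{moore}
\
\begin{enumerate}
\item Let $H,H'\le F_J$ be invariant and let $g\in F_J$. If $\rho_Sg\in HH'N$ whenever $|S|\le s$, then $g\in HH'N$.
\item Let $\Ss$ be a finite family of finite subsets of $\Nn$, closed under intersection. Let $u_S\in F_J$ $(S\in\Ss)$ satisfy $\rho_{S'}u_S\equiv u_{S'}$ whenever $S'\subseteq S$ are in $\Ss$. Then some $u\in F_J$ satisfies $\rho_Su\equiv u_S$ for all $S\in\Ss$.
\end{enumerate}
\end{lem}

We now show that equality and nearness modulo $N$ can be tested on boundedly many coordinates.

\begin{lem}\label{equal}
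Let $w,w'\in\St(\sigma)$. If $\rho_Sw\equiv\rho_Sw'$ whenever $|S|\le s+1$, then $w\equiv w'$.
\end{lem}

\begin{proof}
If $\sigma\cup w$ and $\sigma\cup w'$ are both faces, then $w=[h,i]$ and $w'=[h',i]$ with $h,h'\in F_J$. Apply Lemma \ref{moore}(1) to $h^{-1}h'$, with $H=F_{J\cup\{i\}}$ and $H'=1$.

Otherwise we may assume that $\sigma\cup w$ is not a face. Let $b=(g,\gamma)$ and $b'=(g',\gamma')$ be blocks containing $\sigma\cup w$ and $\sigma\cup w'$, respectively. Fix $a\in\gamma$ and put $h=g'g^{-1}$. Let $a\in S$ and $|S|\le s+1$, and choose $\nu_S\in N$ with $\nu_S\rho_Sw=\rho_Sw'$. By \eqref{inj}, $\sigma\cup\rho_Sw$ is not a face, so neither is $\sigma\cup\rho_Sw'$. Hence $\gamma'\cap S\ne\emptyset$ and $\nu_S\rho_Sb=\rho_Sb'$. In other words, $\gamma\cap S=\gamma'\cap S$ and $\rho_Sh=\nu_S$.

Since $s+1\ge2$, it follows that $\gamma=\gamma'$, so $hb=b'$. The element $\rho_{\{a\}}h$ fixes $\sigma$ pointwise and sends $\rho_{\{a\}}w$ to $\rho_{\{a\}}w'$. As $\rho_{\{a\}}$ is injective on $b'$, we get $h\in F_J$ and $hw=w'$. For $|S|\le s$ we have $\rho_Sh=\rho_S\nu_{S\cup\{a\}}\in N$, so $h\in N$ by \eqref{local}.
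\end{proof}

\begin{lem}\label{near}
Suppose that $\sigma$ is good, and let $w,w'\in\St(\sigma)$. If $\rho_Sw$ is near a point equivalent to $\rho_Sw'$ whenever $|S|\le2s+1$, then $w$ is near a point equivalent to $w'$.
\end{lem}

\begin{proof}
Call a chamber or a block an \emph{$S$-chamber} or an \emph{$S$-block} if it contains $\sigma$, a point equivalent to $\rho_Sw$, and a point equivalent to $\rho_Sw'$.

\emph{Case 1: there is an $S$-chamber whenever $|S|\le s$.} By \eqref{inj} for singletons $S$, both $\sigma\cup w$ and $\sigma\cup w'$ are faces. Write $w=[h,i]$ and $w'=[h',i']$ with $h,h'\in F_J$, and put $H=F_{J\cup\{i\}}$ and $H'=F_{J\cup\{i'\}}$. The existence of an $S$-chamber says that $\rho_S(h^{-1}h')\in HH'N$. By Lemma \ref{moore}(1), $h^{-1}h'\in HH'N$. So some chamber contains $w$ and a point equivalent to $w'$.

\emph{Case 2: there is no $S_0$-chamber for some $S_0$ with $|S_0|\le s$.} Applying $\rho_{S_0}$, we see that there is no $S$-chamber for any $S\supseteq S_0$. This has two consequences for such $S$.

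First, any two $S$-blocks are equivalent. We may translate both so that they contain $v=\rho_Sw$. By Lemma \ref{lift}(2), we may then translate one of them by an element of $N_{\sigma\cup v}$ so that both contain the same point $v'\equiv\rho_Sw'$. The clique $\sigma\cup\{v,v'\}$ is not a face, so the blocks now coincide.

Second, if $b=(g,\gamma)$ is an $S$-block and $S_0\subseteq S'\subseteq S$, then $\gamma\cap S'\ne\emptyset$, since otherwise $\rho_{S'}g$ would be an $S'$-chamber. Thus $\rho_{S'}b$ is an $S'$-block.

Choose a finite $\Omega\supseteq S_0$ such that $\rho_\Omega$ fixes $w$ and $w'$, and let
\[
\Ss=\{S:S_0\subseteq S\subseteq\Omega,\ |S\setminus S_0|\le s+1\}.
\]
For each $S\in\Ss$ the hypothesis gives an $S$-block $b_S=(g_S,\gamma_S)$. For $S'\subseteq S$ in $\Ss$ we have $\rho_{S'}b_S\equiv b_{S'}$, that is, $\gamma_S\cap S'=\gamma_{S'}$ and $\rho_{S'}g_S\equiv g_{S'}$. In particular $\gamma_S\subseteq S$. Since $\Ss$ is closed under intersection, $\gamma=\bigcup_{S\in\Ss}\gamma_S$ satisfies $\gamma\cap S=\gamma_S$ for all $S\in\Ss$.

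Choose $x\in X$ with $\iota_{b_{S_0}}(x_i)=[1,i]$ for all $i\in J$. The same equations hold for every $b_S$, because $\rho_{S_0}b_S\equiv b_{S_0}$ and $\rho_{S_0}$ is injective on $b_S$. Therefore $u_S=g_Sx^{\gamma_S}$ lies in $F_J$, and these elements satisfy the hypothesis of Lemma \ref{moore}(2). Take $u$ from that lemma. Replacing it by $\rho_\Omega u$, we may assume that $\rho_\Omega u=u$. The block $b=(u(x^\gamma)^{-1},\gamma)$ contains $\sigma$, its points are fixed by $\rho_\Omega$, and $\rho_Sb\equiv b_S$ for all $S\in\Ss$.

Thus for each $S\in\Ss$ some point $z_S$ of $b$ has $\rho_Sz_S\equiv\rho_Sw$. The points $\rho_{S_0}z_S$ are equivalent and lie in one block containing $\sigma$, so they coincide by Lemma \ref{lift}(1). By \eqref{inj}, $z_S=z$ does not depend on $S$. If $S$ is any set of size at most $s+1$, then $S\cap\Omega$ is contained in a member of $\Ss$, so
\[
\rho_Sz=\rho_{S\cap\Omega}z\equiv\rho_{S\cap\Omega}w=\rho_Sw .
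\]
Lemma \ref{equal} gives $z\equiv w$. In the same way $b$ contains a point equivalent to $w'$, and the conclusion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
Non-faces and faces of size $k$ are good, because their stabilizers are trivial. Let $j<k$ and assume that all faces of size $j+1$ are good. By translation it suffices to treat $\sigma=\sigma_I$ with $|I|=j$.

The graph $\Lk(\sigma)$ is chordal. It is connected, because the nodes of $\T$ containing $\sigma$ form a subtree and each chamber among them has a point outside $\sigma$. For $v\in\Lk(\sigma)$, the clique $\sigma\cup v$ is good and $N_{\sigma\cup\{v,w\}}\le N_{\sigma\cup w}$ for all $w\in\Lk(\sigma\cup v)$. Since $n_{j+1}=2n_j$, the hypothesis of Proposition \ref{filling} holds with $n_j$ in place of $n$. The groups $N_{\sigma\cup v}$ generate $M_I$. Therefore
\begin{equation}\label{Mflat}
\text{circuits over $\sigma$ of length at most $n_j$ with holonomy in $M_I$ are flat.}
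\end{equation}

Let $c=(v_0,\lambda_1,\ldots,\lambda_\ell,v_\ell)$ be a circuit over $\sigma$ with $\ell\le n_j$ and holonomy in $N_I$. For each $t$, choose a block $(g_t,\gamma_t)$ containing $\sigma\cup\{v_{t-1},\lambda_tv_t\}$, and choose $a_t\in\gamma_t$. Let $S$ contain $a_1,\ldots,a_\ell$, with $|S|\le s_j$. By \eqref{inj}, no $\rho_Sv_t$ lies in $\sigma$, so projecting all vertices and labels gives a circuit $\rho_Sc$ over $\sigma$. Its holonomy lies in $M_I$ by the definition of $N_I$. Hence \emph{$\rho_Sc$ is flat for every such $S$}, by \eqref{Mflat}. We deduce that $c$ is flat by induction on $\ell$.

Suppose $c=(v,\lambda,v)$. For $S$ as above, $\rho_S\lambda\in N_{\sigma\cup\rho_Sv}$. So $\rho_S(\lambda v)=\rho_Sv$, and $\lambda v=v$ by \eqref{inj}. If $\sigma\cup v$ is not a face, then $\lambda=1$. Otherwise $\sigma\cup v=h\sigma_J$ with $|J|=j+1$. Then $h^{-1}\lambda h\in F_J$, and $\rho_S(h^{-1}\lambda h)\in N_J$ for all $S$ as above. Every set of size at most $s_{j+1}$ is contained in such an $S$, so \eqref{local} gives $\lambda\in N_{\sigma\cup v}$. In both cases $c$ is flat.

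Suppose $\ell\ge2$. If $c$ has a shortcut, then the shortened circuit has holonomy in $N_I$, and we are done by induction and Observation \ref{short}. Assume that $c$ has none. Fix $t$, and put
\[
\tau=\sigma\cup v_t,\qquad w=\lambda_t^{-1}v_{t-1},\qquad w'=\lambda_{t+1}v_{t+1}.
\]
Then $w,w'\in\St(\tau)$, and $w$ is near no point of $N_\tau w'$. The clique $\tau$ is a face, since otherwise $w$ and $w'$ would both lie in the unique block containing $\tau$. By Lemma \ref{near}, translated to $\tau$, there is $S_t$ with $|S_t|\le2s_{j+1}+1$ such that $\rho_{S_t}w$ is near no point of $N_{\rho_{S_t}\tau}\,\rho_{S_t}w'$. Applying $\rho_{S_t}$ shows that the same holds for every superset of $S_t$. The set $S=\bigcup_t(S_t\cup\{a_t\})$ has size at most $n_j(2s_{j+1}+2)=s_j$. So $\rho_Sc$ is flat and has no shortcut, contradicting Observation \ref{short}.
\end{proof}

\subsection{The transfer}

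\begin{proof}[Proof of Theorem \ref{partite}]
Let $N=N_\emptyset$. Let $K$ be the set of $N$-orbits of points and $\Lambda$ the set of $N$-orbits of blocks. Composing $\iota_b$ with the quotient map gives a map $Q\to K$ that depends only on the orbit of $b$. It is injective by Lemma \ref{lift}(1), and we again call it $\iota_b$. Let $\overline T$ be the graph on $K$ determined by the images of these maps.

All cliques are good, so we may apply Lemma \ref{lift}(2) and (3) repeatedly, adding the points of a clique $\tau$ one at a time. For $\nu\in N$ this gives:
\begin{enumerate}
\item[(i)] if $w,\nu w\in\St(\tau)$, then $\nu w\in N_\tau w$;
\item[(ii)] if $w,w'\in\St(\tau)$ and $w\simeq\nu w'$, then $w$ is near a point of $N_\tau w'$.
\end{enumerate}

(a) Let $v_1,\ldots,v_\ell$ represent the vertices of a clique of $\overline T$. Suppose that $\tau=\{v_1,\ldots,v_t\}$ is a clique and that all later $v_{t'}$ lie in $\St(\tau)$, as is the case for $t=0$. By (ii), we can move each $v_{t'}$ with $t'>t+1$ by an element of $N_\tau$ so that it is also near $v_{t+1}$. Continuing, we obtain a clique of $T$, and it lies in a block.

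A cycle of $\overline T$ of length $\ell$, with $4\le\ell\le n$, is represented by a circuit over $\emptyset$ with labels in $N$. This circuit is flat, so it has a shortcut, which gives a chord of the cycle.

(b) Take blocks $b,b'$ in distinct orbits. The intersection of their images lifts to a clique in $b$ and to a clique in $b'$. Using (i) point by point, we can translate $b'$ by an element of $N$ so that these two cliques coincide. The intersection of the images is then the image of the set of common points of two distinct blocks, for which (b) has been checked.

(c) The map $g\mapsto(\rho_S(g)M_\emptyset)_{|S|\le s_0}$ induces an embedding of $F/N$ into $\prod_{|S|\le s_0}F/M_\emptyset$. Under this embedding, $\gamma\mapsto x^\gamma N$ is a $0$-local map for each $x\in X$. Define the decoding map $f:F/N\to K^k$ by
\[
f(gN)=\bigl(N[g,1],\ldots,N[g,k]\bigr).
\]
Then $f(gx^\gamma N)=\iota_{(g,\gamma)}(x)$. Thus every copy of the code of $X$ is decoded to a copy of $X$, as in Section \ref{semi}. Pull the given coloring back along $f$. Corollary \ref{subgroup} supplies the finite set $\Lambda_0$.
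\end{proof}

\section{From partite hypergraphs to structures}\label{pictures}

It remains to insert Theorem \ref{partite} into the partite construction of \nes\ and R\"odl \cite{NR89}.

\begin{proof}[Proof of Theorem \ref{main}]
Identify the ordered set underlying $A$ with $[k]$. By Ramsey's theorem, choose $m$ such that every $r$-coloring of the $k$-subsets of $[m]$ has a homogeneous set of size $|B|$. We may assume $n\geq3$.

A \emph{picture} consists of a countable $L$-structure $P$, a map $\pi:P\to[m]$, a family $\B$ of substructures covering $P$, and a finite $\B_0\subseteq\B$. We require that $\pi$ be injective on each member of $\B$, that each member, ordered by $\pi$, be isomorphic to $B$, and that (2) and (3) hold. A copy of $A$ is \emph{active} if it lies in a member of $\B_0$. The initial picture is a disjoint union of copies of $B$, one over each $|B|$-subset of $[m]$, with $\B_0=\B$.

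\smallskip
\noindent\emph{Claim.} For every picture $P$ and every $k$-set $\alpha\subseteq[m]$ there is a picture $P'$ with the following property. For each $r$-coloring of the active copies of $A$ in $P'$, there is an embedding $P\to P'$, preserving $\pi$ and sending $\B_0$ into $\B_0'$, under which all active copies of $A$ in $P$ with $\pi$-image $\alpha$ receive one color.
\smallskip

Let $X$ be the set of increasing enumerations of these active copies, and let $Q$ be the set of their entries. If $X$ is empty, take $P'=P$. Otherwise apply Theorem \ref{partite}. For $b\in\Lambda$, let $P_b$ be a copy of $P$ in which each $q\in Q$ is renamed $\iota_b(q)$ and all other elements are new.

For $y,z\in X$, the set $\eq(y,z)$ is a substructure of $A$, being the set on which two embeddings agree. Hence so is every set $I$ in Theorem \ref{partite}(b). Thus for $b\neq b'$ the set $P_b\cap P_{b'}$ is a substructure of both $P_b$ and $P_{b'}$, and both induce the same structure and the same map $\pi$ on it. The union $P'$ of the $P_b$ is therefore an $L$-structure having each $P_b$ as a substructure. Let $\B'$ be the union of the copies of $\B$ in all $P_b$. Let $\B'_0$ be the union of the copies of $\B_0$ in the $P_b$ with $b\in\Lambda_0$. The coloring property is Theorem \ref{partite}(c), so it remains to verify (2) and (3). Observe that
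\begin{equation}\label{meet}
\parbox{0.83\textwidth}{for $b\ne b'$, the set $P_b\cap P_{b'}$ lies in a copy of $A$ inside a member $D$ of the family of $P_b$.}
\end{equation}
For (3), let $B'$ and $B''$ come from $P_b$ and $P_{b'}$, where we may assume $b\ne b'$. If $D=B'$ we are done. Otherwise $B'\cap B''\subseteq B'\cap D$, and we use (3) in $P_b$.

For (2), the condition on tuples is clear. The family $\{P_b:b\in\Lambda\}$ is $n$-acyclic, since it arises from an $n$-acyclic family by adding elements that each lie in just one member. Let $\Gamma^+$ be its graph, which contains $\Gamma(\B')$. By \eqref{meet}, $\Gamma(\B')$ induces on each $P_b$ exactly the copy of $\Gamma(\B)$. Every clique of $\Gamma(\B')$ lies in some $P_b$, and hence in a member of $\B'$.

Suppose $Z$ is a hole of $\Gamma(\B')$ of length at most $n$. It lies in no $P_b$, so the graph induced on $Z$ by $\Gamma^+$ is chordal and not complete. By (C2), it is separated by the intersection of two distinct maximal cliques. This intersection lies in some $P_b\cap P_{b'}$ with $b\ne b'$, so it is a clique of $\Gamma(\B')$ by \eqref{meet}. But no clique separates a hole. This proves the Claim.

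Apply the Claim once for each $k$-subset of $[m]$, starting from the initial picture. Let $C$ be the last picture, linearly ordered so that $\pi$ is non-decreasing. Then (2)--(4) hold. Given an $r$-coloring of $\binom CA$, go back through the steps. We obtain a copy of the initial picture, whose copies of $B$ belong to $\B_0$, in which the color of an active copy of $A$ depends only on its $\pi$-image. By the choice of $m$, one of these copies of $B$ is homogeneous. This proves (1).

Finally let $L$ be relational, and let $V$ be the substructure of $C$ on $\bigcup\B_0$. There are finitely many nonempty sets of the form $B'\cap V$ with $B'\in\B$. For each, choose one such $B'$, and attach to $V$ a copy of $B'$ whose elements outside $V$ are new. The resulting finite family contains $\B_0$ and induces the same graph on $V$ as $\B$ does, and each new element lies in only one member. So (1)--(4) persist.
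\end{proof}

\section{Concluding Remarks}\label{conclusion}

\subsection{Related work}

The closest earlier result is that of Reiher and R\"odl \cite{RR}. For edges of linear hypergraphs they obtain a finite system of copies, together with an optimal bound on the number of copies that must be added to a small subsystem to make it a forest. We have not pursued such bounds. Their induction is on the girth, whereas ours treats all lengths up to $n$ at once and descends through the sets along which copies can meet.

Bergelson and Leibman \cite{BL03} extended their polynomial recurrence theorems to nilpotent groups. In Theorem \ref{phj} locality takes the place of nilpotence: the elements already chosen are trivial in the coordinates that carry leading terms, so conjugating by them does no harm.

Groups with highly acyclic coset systems were constructed, by induction over subsets of generators, by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} and by Otto \cite{Otto}. The groups $M_I$ follow that pattern. The alternation with the groups $N_I$ is what makes the quotient Ramsey. The proof of Lemma \ref{moore} adapts Moore's argument that simplicial groups satisfy the extension condition (see \cite[\S17]{May}).

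\subsection{Finite systems}

In the presence of function symbols our acyclic system is countable, with a finite Ramsey subsystem. This was enough to obtain finite witnesses in Theorems \ref{girth} and \ref{lattices}. The truncation used for relational signatures may produce intersections that are not substructures, which leaves the following open.

\begin{qu}
Can $C$ in Theorem \ref{main} be taken finite for every signature?
\end{qu}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{moore}]
Recall that $N$ is an invariant normal subgroup of $F_J$, and that the projections are commuting idempotents.

(1) Choose a finite $\Omega$ with $\rho_\Omega g=g$. The hypothesis and the conclusion depend only on the double coset $HgH'$. We go through the sets $S\subseteq\Omega$ with $|S|\le s$, changing $g$ within this double coset so that $\rho_Sg\equiv1$ for all sets treated so far.

At the step for $S$, write $\rho_Sg\equiv hh'$ with $h\in H$ and $h'\in H'$. Applying $\rho_S$, we may assume that $h$ and $h'$ are fixed by $\rho_S$. Put $g'=h^{-1}g(h')^{-1}$. Then $\rho_\Omega g'=g'$ and $\rho_Sg'\equiv1$. If $S'$ was treated earlier, then
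\[
\rho_{S'}(h)\rho_{S'}(h')\equiv\rho_S\rho_{S'}g\equiv1,
\]
so $\rho_{S'}g'\equiv\rho_{S'}(h)^{-1}\rho_{S'}(h')^{-1}\equiv1$. Replace $g$ by $g'$. At the end, $\rho_Sg=\rho_{S\cap\Omega}g\in N$ whenever $|S|\le s$, and $g\in N$ by \eqref{local}.

(2) Start with $u=1$ and go through $\Ss$. At the step for $S$, replace $u$ by $u'=u\,\rho_S(u^{-1}u_S)$. Then $\rho_Su'=\rho_Su_S\equiv u_S$. If $S'$ was treated earlier, then
\[
\rho_{S\cap S'}u\equiv\rho_{S\cap S'}u_{S'}\equiv u_{S\cap S'}\equiv\rho_{S\cap S'}u_S .
\]
Hence $\rho_{S'}u'=\rho_{S'}(u)\,\rho_{S\cap S'}(u^{-1}u_S)\equiv u_{S'}$.
\end{proof}

\end{document}
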